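# The Riemann Problem with Arbitrary Data for Systems with a Convex Entropy

Claude

*Autonomous unpublished manuscript*

## Contents

1 - Introduction
2 - An envelope formula for degenerate critical points
3 - Self-similar oscillations
4 - A priori estimates
5 - The vanishing viscosity limit
6 - Bounds on the total variation
7 - Gas dynamics and magnetohydrodynamics
References

## 1 - Introduction

The Riemann problem for a system of $n$ conservation laws asks for a solution of

$$u_t+f(u)_x=0,\tag{1.1}$$

$$u(0,x)=\begin{cases}u^-&\text{if }x<0,\\ u^+&\text{if }x>0.\end{cases}\tag{1.2}$$

The state $u$ ranges in an open convex set $\Omega\subset\mathbb R^n$, and the flux $f$ is $C^\infty$. We assume that the system has a *strictly convex entropy*, that is, there are $C^\infty$ functions $\eta,q$ with

$$Dq=D\eta\,Df,\qquad D^2\eta>0.\tag{1.3}$$

Because of scale invariance, one looks for a function $u(t,x)=U(\xi)$ of the variable $\xi=x/t$. We call $U$ an *entropy solution* if $U=u^\pm$ for $\pm\xi$ large, the functions $U$, $f(U)$, $\eta(U)$, $q(U)$ are locally integrable, and

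$$\big(f(U)-\xi U\big)'+U=0,\qquad \big(q(U)-\xi\eta(U)\big)'+\eta(U)\le0\tag{1.4}$$

in the sense of distributions. Then $u$ is a weak solution of (1.1)-(1.2), and $\eta(u)_t+q(u)_x\le0$.

Lax [Lx] solved this problem for nearby states, when the system is strictly hyperbolic and each field is genuinely nonlinear or linearly degenerate. The condition on the fields was relaxed by Liu [L2], and removed by Tzavaras [T] and by Bianchini and Bressan [BB]. The paper [BB] settles the whole Cauchy problem under two hypotheses: strict hyperbolicity and small total variation. These two hypotheses also underlie later extensions such as [HJ]; see the survey [B].

Once they are dropped, even the existence of a solution to (1.1)-(1.2) has been known only for special classes of systems. Three techniques have been used.

**1 - Wave curves.** One describes globally the shock and rarefaction curves and shows that they intersect. This works for gas dynamics [L1], [Sm], [MP]. For general systems with a convex entropy, Mock [Mo] and Sever [Se] used topological arguments, assuming strict hyperbolicity, genuine nonlinearity and further global conditions.

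**2 - Self-similar viscosity.** Following Kalashnikov, Tupciev and Dafermos [D1], one adds the term $\varepsilon t\,u_{xx}$, which preserves the scaling. To pass to the limit one needs a uniform $BV$ bound. This was obtained for classes of $2\times2$ systems [D1], [DD], [ST], and for small data [T].

**3 - Compensated compactness.** Here the $BV$ bound is replaced by a large family of entropies [DP]. Such a family is in general not available when $n\ge3$.

We show that, for self-similar solutions, *the single entropy in (1.3) already excludes all oscillations*. The states among which a sequence of approximations can oscillate at speed $\xi$ are critical points of a potential, at a common level $c(\xi)$. The entropy inequality bounds $c'(\xi)$ from below. An envelope formula computes $c'(\xi)$ exactly, and by convexity the two are compatible only if there is a single state. The critical points may be arbitrarily degenerate, and we handle this by an argument of Morse–Sard type.

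To exclude concentrations we use a coercivity condition.

**(H)** For every $a\in\mathbb R^n$ and $r\in\mathbb R$, the set $\{u\in\Omega\,;\ \eta(u)-a\cdot u\le r\}$ is compact.

In other words, $\eta$ is superlinear at infinity and tends to $+\infty$ at $\partial\Omega$. The *entropy variable* $v=D\eta(u)$ then maps $\Omega$ diffeomorphically onto $\mathbb R^n$. We consider the approximation $u_t+f(u)_x=\varepsilon t\,v_{xx}$, whose self-similar solutions satisfy

$$\varepsilon v''=f(u)'-\xi u',\qquad u(\pm\infty)=u^\pm.\tag{1.5}$$

**Theorem 1.** *Assume (1.3) and (H). Then, for every pair of states $u^-,u^+\in\Omega$, the Riemann problem (1.1)-(1.2) has an entropy solution.*

*More precisely, there are constants $C,\Lambda$ such that for each $0<\varepsilon\le1$ the problem (1.5) has a smooth solution $u^\varepsilon$ with the following properties.*

**Entropy bounds:**
$$\int_{-\Lambda}^{\Lambda}\Big(\varepsilon|(v^\varepsilon)'|^2+|\eta(u^\varepsilon)|\Big)\,d\xi\le C.\tag{1.6}$$

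**Localization:**
$$|u^\varepsilon(\xi)-u^\pm|+\varepsilon|(v^\varepsilon)'(\xi)|\le C\sqrt\varepsilon\,e^{-(|\xi|-\Lambda)/\varepsilon}\qquad\text{for }\pm\xi\ge\Lambda.\tag{1.7}$$

**Convergence:** *Every sequence $\varepsilon\to0$ has a subsequence along which $\|u^\varepsilon-U\|_{L^1(\mathbb R)}\to0$, where $U$ is an entropy solution.*

The next theorem gives uniform $BV$ bounds for large data. By a *closed contact curve* we mean a closed regular curve in $\Omega$ on which $f(u)-\xi u$ is constant, for some fixed $\xi$.

**Theorem 2.** *In the setting of Theorem 1, assume in addition:*

**(P)** *For every $r>0$, the states $u$ such that $|f(u)-\xi u|\le r$ for some $|\xi|\le r$ lie in a compact subset of $\Omega$.*

*Then all the $u^\varepsilon$ take values in one compact subset of $\Omega$. If moreover the system is strictly hyperbolic and has no closed contact curve, then*

$$\sup_{0<\varepsilon\le1}\ \mathrm{Tot.Var.}\{u^\varepsilon\}<\infty.\tag{1.8}$$

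A strictly hyperbolic system has no closed contact curve if its fields are genuinely nonlinear. The same is true whenever $n=2$, because a nonvanishing vector field on a convex planar domain has no closed orbit.

The physical entropy of a gas does not satisfy (H), and a vacuum can indeed appear. The method still applies. In Lagrangian coordinates, plane waves in a continuum are governed by

$$w_t-z_x=0,\qquad z_t-\sigma_x=0,\qquad E_t-(\sigma\cdot z)_x=0.\tag{1.9}$$

Here the strain $w$ ranges in an open convex set $\mathcal O\subset\mathbb R^d$, $z$ is the velocity and $s$ is the specific entropy. The total energy, stress and temperature are $E=e(w,s)+|z|^2/2$, $\sigma=e_w$ and $\theta=e_s$. We assume:

**(E1)** The function $e\ge0$ is $C^\infty$ on $\mathcal O\times\mathbb R$, with $e_{ww}>0$ and $\theta>0$. It tends to $+\infty$ as $w\to\partial\mathcal O$ with $s$ fixed, and as $s\to+\infty$ with $w$ fixed.

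**(E2)** Uniformly for $s$ in bounded sets and $\lambda$ in compact subsets of $]0,\infty[$, one has $\theta\le C(1+|\sigma|)$, and a bound on $|\sigma-\lambda w|$ implies a bound on $|w|$.

**Theorem 3.** *Assume (E1)-(E2), let the states $(w^\pm,z^\pm,s^\pm)$ be arbitrary, and set $s_*=\min\{s^-,s^+\}$. Then there are functions $w,z,s$ of $\xi$, equal to the given states for $\pm\xi$ large, a vector $m\in\mathbb R^d$ and a number $\mu\ge0$ with the following properties.*

**Conservation:** *The functions $w,z,\sigma,E,\sigma\cdot z$ are locally integrable. The equations (1.9) are satisfied in the sense of distributions by*

$$w(x/t)+t\,m\,\delta_0(x),\qquad z(x/t),\qquad \sigma(x/t),\qquad E(x/t)+t\,\mu\,\delta_0(x).$$

**Entropy:** *The function $s(x/t)$ is nondecreasing in $t$, for every $x\ne0$.*

**Concentration:** *For some limit point $\sigma_0$ of $\sigma(\xi)$ as $\xi\to0$, one has*

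$$\mu=\sigma_0\cdot m\ \ge\ \sup_{a\in\mathcal O}\ \sigma(a,s_*)\cdot m.\tag{1.10}$$

The theorem covers the full $7\times7$ system of ideal magnetohydrodynamics, with any nonzero longitudinal field and any $\gamma>1$. In that case (1.10) says that either $m=0$ and $\mu=0$, or a vacuum opens at $x=0$ (Remark 7.1).

These results compare with earlier ones as follows.

**1.** Theorem 1 does not require small data, strict hyperbolicity, any condition on the characteristic fields, or any growth condition on $f$. It applies to every system with a uniformly convex entropy on $\mathbb R^n$, for example to $u_t+\nabla\psi(u)_x=0$ with $\psi$ an arbitrary smooth function. It also covers plane waves in anisotropic elasticity and in nonlinear optics, for convex energies satisfying (H).

**2.** The convergence theorem in [D1] assumes bounds on both the amplitude and the total variation. In the presence of a convex entropy, the second bound turns out to be unnecessary (Corollary 5.1). Theorem 2 supplies both bounds for a general class of $n\times n$ systems with large data.

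**3.** For magnetohydrodynamics, solutions built from wave curves have long been studied [Go], [To]. We are not aware of an earlier existence proof valid for all data. For the Euler equations, Theorem 3 needs no convexity of the isentropes.

**Remark 1.1.** Our results concern Riemann data only. They give no uniqueness, and they do not settle the general Cauchy problem with large data, or the convergence of approximations with time-independent viscosity. Some hypothesis like (H) is needed in Theorem 1, as shown by the vacuum in the $p$-system and by the singular shocks of [KK].

Section 2 contains the envelope formula, and Section 3 uses it to exclude oscillations. The viscous profiles are constructed and estimated in Section 4. The three theorems are then proved in Sections 5, 6 and 7.

## 2 - An envelope formula for degenerate critical points

Suppose that $z(t)$ is a critical point of $H(y(t),\cdot)$, with critical value $c(t)$. If $z(\cdot)$ is differentiable, the chain rule gives $c'=H_y\cdot y'$. We need this formula with no information at all on $z(\cdot)$. The proof adapts the classical induction for the Morse–Sard theorem, as presented in [Mi, §3].

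**Lemma 2.1.** *Let $H(y,z)$ be $C^\infty$ on an open subset of $\mathbb R^p\times\mathbb R^k$. Let $y(\cdot)$ and $c(\cdot)$ be functions on an interval. Call $\mathcal N$ the set of points $t$ where $y$ and $c$ are differentiable and where, for some $z$,*

$$H_z(y(t),z)=0,\qquad H(y(t),z)=c(t),\qquad c'(t)\ne H_y(y(t),z)\cdot y'(t).\tag{2.1}$$

*Then $\mathcal N$ has measure zero.*

**Proof.** We use induction on $k\ge0$. For each $t\in\mathcal N$ choose a point $z(t)$ satisfying (2.1). No measurability is needed, since we only estimate outer measures.

Call $t$ *flat* if all the derivatives of $H$ with respect to $z$, of every order $\ge1$, vanish at $(y(t),z(t))$. When $k=0$, every point is flat.

**1.** Suppose that $t$ is not flat. Since $H_z=0$, there are a derivative $h=\partial_z^\alpha H$ with $|\alpha|\ge1$ and an index $i$ such that

$$h=0,\qquad \partial h/\partial z_i\ne0\tag{2.2}$$

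at $(y(t),z(t))$. By the implicit function theorem, the set where (2.2) holds is covered by countably many smooth graphs $z_i=\zeta(y,\hat z)$, where $\hat z\in\mathbb R^{k-1}$ denotes the remaining components of $z$.

Let $\tilde H(y,\hat z)$ be the restriction of $H$ to one of these graphs. At a point of the graph where $H_z=0$, the chain rule gives $\tilde H_{\hat z}=0$ and $\tilde H_y=H_y$. Hence $t$ belongs to the exceptional set of $\tilde H$, which is null by the inductive hypothesis. There are countably many choices of $\alpha$, $i$ and $\zeta$. Therefore the non-flat points form a null set.

**2.** Suppose that $t$ is flat. As $(\tau,z)\to(t,z(t))$ we have

$$H(y(\tau),z)-H(y(t),z)=\Big(H_y(y(t),z(t))\cdot y'(t)+o(1)\Big)(\tau-t).$$

By (2.1) and flatness, there is $\delta(t)>0$ such that, whenever $|\tau-t|<\delta(t)$ and $|z-z(t)|<\delta(t)$,

$$\big|c(\tau)-c(t)-H(y(\tau),z)+H(y(t),z)\big|\ge\delta(t)\,|\tau-t|,\tag{2.3}$$

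$$\big|H(y(t),z)-H(y(t),z(t))\big|\le|z-z(t)|^{k+1}.\tag{2.4}$$

If $\tau\in\mathcal N$ and $z=z(\tau)$, the left hand sides of (2.3) and (2.4) coincide.

Split the flat points into countably many sets $\mathcal N'$ with the following property: for some $\delta>0$ one has $\delta(t)\ge\delta$ on $\mathcal N'$, while $t$ and $z(t)$ range in cubes of diameter $<\delta$. Then

$$\delta\,|\tau-t|\le|z(\tau)-z(t)|^{k+1}\qquad\text{for all }t,\tau\in\mathcal N'.$$

If $k=0$, the set $\mathcal N'$ has at most one point. Otherwise, divide the cube containing the points $z(t)$ into $N^k$ equal subcubes. The values of $t$ corresponding to one subcube form a set of diameter $O(N^{-k-1})$. The outer measure of $\mathcal N'$ is thus $O(1/N)$ for every $N$, hence zero. $\square$

## 3 - Self-similar oscillations

In this section only (1.3) is assumed. We write $v=D\eta(u)$ and denote the relative entropy by

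$$\eta(u|a)=\eta(u)-\eta(a)-D\eta(a)\cdot(u-a).$$

It is positive for $u\neq a$. For $\xi\in\mathbb R$ and $g\in\mathbb R^n$, consider the potential

$$H(\xi,g,u)=v\cdot\big(f(u)-\xi u-g\big)-q(u)+\xi\eta(u).\tag{3.1}$$

This function goes back to Godunov's description of viscous shock profiles as gradient lines [G]. From (1.3) one obtains

$$dH=\big(f(u)-\xi u-g\big)\cdot dv+\big(\eta(u)-v\cdot u\big)\,d\xi-v\cdot dg.\tag{3.2}$$

In particular, the critical points of $H(\xi,g,\cdot)$ are the solutions of $f(u)-\xi u=g$.

**Proposition 3.1.** *Let $g(\xi)$ and $c(\xi)$ be differentiable almost everywhere on an interval. For a.e. $\xi$, let $\nu_\xi$ be a probability measure on $\Omega$ for which $u$ and $\eta(u)$ are integrable. Assume that, for a.e. $\xi$,*

$$f(u)-\xi u=g(\xi),\qquad H(\xi,g(\xi),u)=c(\xi)\qquad\text{for all }u\in\operatorname{supp}\nu_\xi,\tag{3.3}$$

$$g'(\xi)=-\int u\,d\nu_\xi,\qquad c'(\xi)\ge\int\eta(u)\,d\nu_\xi.\tag{3.4}$$

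*Then $\nu_\xi$ is a Dirac mass for a.e. $\xi$.*

**Proof.** Apply Lemma 2.1 with $y=(\xi,g(\xi))$ and $z=u$. For a.e. $\xi$ and every $a\in\operatorname{supp}\nu_\xi$, by (3.2) and (3.4) we get

$$c'(\xi)=\eta(a)-D\eta(a)\cdot a-D\eta(a)\cdot g'(\xi)=\int\Big(\eta(a)+D\eta(a)\cdot(u-a)\Big)\,d\nu_\xi(u).$$

The inequality in (3.4) now becomes $\int\eta(u|a)\,d\nu_\xi(u)\le0$. Hence $\nu_\xi$ is concentrated at $a$. $\square$

## 4 - A priori estimates

Assume (1.3) and (H). Adding a constant, we can take $\eta\ge0$. Fix a smooth function $\bar u(\xi)$ with values in the segment $[u^-,u^+]$ and equal to $u^\pm$ for $\pm\xi\ge1$. Set $\bar v=D\eta(\bar u)$ and $v^\pm=D\eta(u^\pm)$.

By (H), for every $\kappa>0$ there is $C_\kappa$ such that

$$|u|\le\kappa\,\eta(u|\bar u)+C_\kappa,\qquad \eta(u)\le2\,\eta(u|\bar u)+C.\tag{4.1}$$

In particular, a bound on $\eta(u|\bar u)$ confines $u$ to a compact subset of $\Omega$.

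The differential equation in (1.5) can be written as

$$\varepsilon v''=Mv',\qquad M=\big(Df(u)-\xi I\big)\big(D^2\eta(u)\big)^{-1}.\tag{4.2}$$

The matrix $M$ is symmetric, by (1.3). For a solution of (4.2), define

$$g=f(u)-\xi u-\varepsilon v',\qquad c=H(\xi,g,u).\tag{4.3}$$

By (3.2), these functions satisfy

$$g'=-u,\qquad c'=\eta(u)+\varepsilon|v'|^2.\tag{4.4}$$

As in [D1], we first solve the problem on a bounded interval by a fixed point argument.

**Proposition 4.1.** *For $0<\varepsilon\le1$, the problem (1.5) has a smooth solution satisfying (1.6)-(1.7). The corresponding functions $g,c$ are locally bounded, uniformly in $\varepsilon$.*

**Proof. 1.** Let $R\ge1$ and let $\varepsilon>0$ be arbitrary. Consider a solution of (4.2) on $[-R,R]$ with $v(\pm R)=v^\pm$, and set

$$\mathcal E=\int_{-R}^R\Big(\varepsilon|v'|^2+\eta(u|\bar u)\Big)\,d\xi.$$

The function $H(\xi,g,u)-H(\xi,g,\bar u)$ vanishes at $\xi=\pm R$. By (3.2) and (4.4), its derivative is

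$$\varepsilon|v'|^2+\eta(u|\bar u)-\bar v'\cdot\big(f(\bar u)-\xi\bar u-g\big).$$

Therefore

$$\mathcal E\le C+C\int_{-1}^1|g|\,d\xi.\tag{4.5}$$

**2.** We claim that, with $C_0$ independent of $R$ and $\varepsilon$,

$$\mathcal E+\sup|g|\le C_0\,(R+\varepsilon).\tag{4.6}$$

Set $G=|g(R)|$. For $K>0$, let $[\xi_1,R]$ be the largest interval on which $|v-v^+|\le K$. There $u$ and $f(u)$ are bounded in terms of $K$. Hence (4.3)-(4.4) give

$$|\varepsilon v'+g(R)|\le C_KR\qquad\text{on }[\xi_1,R].$$

Suppose that $G\ge2C_KR$. Then the component of $\varepsilon v'$ in the direction of $-g(R)$ is at least $G/2$. Two cases can occur.

- If $\xi_1>-R$, the curve $v$ travels a distance at least $K$. Hence $\mathcal E\ge KG/2$.
- If $\xi_1=-R$, an integration gives $\varepsilon|v^+-v^-|\ge RG$.

In all cases we have $G\le2C_KR+2\mathcal E/K+\varepsilon|v^+-v^-|$. Moreover, by (4.1),

$$\sup|g|\le G+\int_{-R}^R|u|\,d\xi\le G+\kappa\mathcal E+2C_\kappa R.$$

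Insert these bounds in (4.5), with $K$ large and $\kappa$ small. This proves (4.6).

**3.** We now construct a solution on $[-R,R]$. Given $\tilde v\in C^1([-R,R])$, let $\mathcal T\tilde v$ be the solution of

$$\varepsilon v''=M(\xi,\tilde v)\,\tilde v',\qquad v(\pm R)=v^\pm.$$

The map $\mathcal T$ is continuous and compact on $C^1$. Let $\ell$ be the affine function with boundary values $v^\pm$.

If $v-\ell=\lambda(\mathcal Tv-\ell)$ with $0<\lambda\le1$, then $v$ solves (4.2) with viscosity $\varepsilon/\lambda\ge\varepsilon$. By (4.6), $\|v'\|_{L^2}$ is bounded independently of $\lambda$, and hence so is $\|v\|_{L^\infty}$. Then (4.3) and (4.6) bound $\|v'\|_{L^\infty}$. By the Leray–Schauder theorem [GT, Theorem 11.3], $\mathcal T$ has a fixed point.

**4.** From now on $\varepsilon\le1$, so that $\mathcal E\le2C_0R$. We show that $\mathcal E$ is bounded independently of $R$.

Let $0<\alpha\le1/(2C_0)$ and set $L=\alpha\mathcal E\le R$. We can assume $L\ge1$. At some point $\xi_1\in[-L,L]$ one has

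$$\varepsilon|v'|^2+\eta(u|\bar u)\le1/\alpha.$$

At this point $|f(u)|+\varepsilon|v'|\le C_\alpha$. Moreover, by (4.1),

$$|\xi_1u(\xi_1)|\le(\kappa+C_\kappa\alpha)\,\mathcal E,\qquad \int_{-L}^L|u|\,d\xi\le(\kappa+2C_\kappa\alpha)\,\mathcal E.$$

Hence

$$\sup_{[-1,1]}|g|\le C_\alpha+(2\kappa+3C_\kappa\alpha)\,\mathcal E.$$

Choosing first $\kappa$ and then $\alpha$ small enough, from (4.5) we conclude

$$\mathcal E+\sup_{[-1,1]}|g|\le C.\tag{4.7}$$

**5.** Let $\mathcal B\subset\Omega$ be a closed ball with center $u^+$ and radius $r$. Choose $\Lambda_0\ge1$ so that $M\le-I$ for $u\in\mathcal B$ and $\xi\ge\Lambda_0$.

Given a small $\kappa>0$, set $\Lambda=\Lambda_0+C/\kappa$ and take $R>\Lambda$. By (4.7), at some $\xi_1\in[\Lambda_0,\Lambda]$ one has $\varepsilon|v'|^2+\eta(u|u^+)\le\kappa$. In particular, $|u(\xi_1)-u^+|<r/2$. For $\xi\ge\xi_1$, as long as $u$ remains in $\mathcal B$, (4.2) implies

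$$|v'(\xi)|\le\sqrt{\kappa/\varepsilon}\;e^{-(\xi-\xi_1)/\varepsilon}.$$

Thus $u$ moves by at most $C\sqrt{\kappa\varepsilon}<r/2$, and never leaves $\mathcal B$. Integrating backward from $\xi=R$, we obtain (1.7) on $[\Lambda,R]$. The argument for $\xi<0$ is symmetric.

**6.** The bound (1.6) follows from (4.1) and (4.7). These also show that $g$ is locally bounded. The function $c$ is nondecreasing, and by (1.7) it is locally bounded for $|\xi|\ge\Lambda$. Hence it is locally bounded everywhere.

For fixed $\varepsilon$, the solutions are bounded in $C^2_{loc}$, uniformly in $R$. Letting $R\to\infty$ along a subsequence, we obtain a solution of (1.5) with the same bounds. $\square$

## 5 - The vanishing viscosity limit

We recall the fundamental theorem on Young measures [Ba]. Let $u_j:J\to\Omega$ be measurable on a bounded interval, and assume that $\int_J\Theta(u_j)\,d\xi\le C$ for some continuous $\Theta\ge0$ with compact sublevel sets. Then there are a subsequence and probability measures $\nu_\xi$ on $\Omega$ with the following properties, where $h(\xi,u)$ is any Carathéodory function.

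- If the sequence $h(\xi,u_j)$ is equi-integrable, it converges weakly in $L^1$ to $\int h\,d\nu_\xi$.
- If $h\ge0$, then $\liminf\int_Jh(\xi,u_j)\,d\xi\ge\int_J\int h\,d\nu_\xi\,d\xi$.
- If almost every $\nu_\xi$ is a Dirac mass, then $u_j$ converges in measure.

**Proof of Theorem 1. 1.** Take the solutions given by Proposition 4.1, and a sequence $\varepsilon\to0$. By (1.6)-(1.7) and (H), a subsequence generates probability measures $\nu_\xi$, and the $u^\varepsilon$ are locally equi-integrable.

By (4.4), along a further subsequence $g^\varepsilon\to g$ locally uniformly, where $g$ is locally absolutely continuous and $g'=-\int u\,d\nu_\xi$.

By Helly's theorem we can also assume that $c^\varepsilon\to c$ pointwise. The limit $c$ is nondecreasing, and

$$c(b)-c(a)\ge\int_a^b\!\!\int\eta(u)\,d\nu_\xi\,d\xi\qquad\text{for all }a<b.\tag{5.1}$$

Hence (3.4) holds almost everywhere.

**2.** By (1.6)-(1.7),

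$$f(u^\varepsilon)-\xi u^\varepsilon-g^\varepsilon=\varepsilon(v^\varepsilon)'\to0\qquad\text{in }L^2.$$

Moreover, $H(\xi,g^\varepsilon,u^\varepsilon)=c^\varepsilon$. Outside a set of arbitrarily small measure, the values of $u^\varepsilon$ lie in a fixed compact set. Therefore the function

$$h(\xi,u)=\min\Big\{1,\ |f(u)-\xi u-g(\xi)|+|H(\xi,g(\xi),u)-c(\xi)|\Big\}$$

satisfies $h(\xi,u^\varepsilon)\to0$ locally in measure. This proves (3.3).

**3.** By Proposition 3.1, $\nu_\xi$ is a Dirac mass at a point $U(\xi)\in\Omega$. Convergence in measure, equi-integrability and (1.7) give $\|u^\varepsilon-U\|_{L^1}\to0$, and $U=u^\pm$ for $\pm\xi>\Lambda$.

The identities (3.3) now read

$$f(U)-\xi U=g,\qquad q(U)-\xi\eta(U)=-c.$$

Since $U$ and $\eta(U)$ are locally integrable, so are $f(U)$ and $q(U)$. Finally, (1.4) follows from $g'=-U$ and (5.1). $\square$

The same proof works for a general viscosity matrix, and without (H), whenever an amplitude bound is available. This includes the choice $B=I$ made in [D1].

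**Corollary 5.1.** *Assume (1.3). Let $B(u)$ be smooth, and let the symmetric part of $D^2\eta\,B$ be positive definite. Let $u^\varepsilon$ solve*

$$\varepsilon\big(B(u)u'\big)'=f(u)'-\xi u'$$

*on an open interval, with values in a fixed compact subset of $\Omega$. Then every sequence $\varepsilon\to0$ has a subsequence converging in $L^1_{loc}$ to a function that satisfies (1.4).*

**Proof.** Multiply the equation by $\varphi^2D\eta(u)$, where $\varphi$ is a cutoff function, and integrate by parts. This shows that $\varepsilon|u'|^2$ is bounded in $L^1_{loc}$.

Set $g=f(u)-\xi u-\varepsilon Bu'$ and $c=H(\xi,g,u)$. Then $g'=-u$ and $c'=\eta(u)+\varepsilon v'\cdot Bu'$. Both functions are locally bounded, and the three steps above apply. $\square$

## 6 - Bounds on the total variation

**Proof of Theorem 2.** By (1.7) it suffices to work on $[-\Lambda,\Lambda]$. We drop the index $\varepsilon$ and set

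$$F=\varepsilon v'=f(u)-\xi u-g.$$

By (1.6) and (4.2),

$$\int_{-\Lambda}^\Lambda|F|\,|v'|\,d\xi\le C,\qquad F'=Mv'.\tag{6.1}$$

**1.** Since $g$ is bounded, by (P) there is $\rho$ such that $|F|\ge1$ whenever $|v|\ge\rho$. By (6.1), the part of the curve $v$ outside the ball of radius $\rho$ has length at most $C$. Hence $v$ is uniformly bounded, which proves the first assertion. In particular, $M$ is uniformly bounded and $g$ is uniformly Lipschitz.

**2.** Assume now that the system is strictly hyperbolic and that (1.8) fails. By (1.6), this can only happen along a sequence $\varepsilon\to0$. We shall construct a closed contact curve.

Fix $\delta>0$ and cut $[-\Lambda,\Lambda]$ into finitely many intervals of length $\le\delta$. In each of them, consider those components of the set $\{|F|<2\delta\}$ which contain a point where $|F|\le\delta$. Outside these components the curve $v$ has length at most $C/\delta$, by (6.1).

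On any such component which is not the whole interval, $|F|$ passes from $\delta$ to $2\delta$. Since $|F'|\le C|v'|$, this contributes at least $\delta^2/C$ to the integral in (6.1). The number of components is thus bounded independently of $\varepsilon$. Hence one of them carries an arbitrarily long arc.

We can therefore find $\delta_j\to0$, viscosities $\varepsilon_j\le\delta_j$ and compact intervals $I_j$ such that

$$|I_j|\le\delta_j,\qquad |F|\le2\delta_j\ \text{ on }I_j,\qquad \int_{I_j}|v'|\,d\xi\to\infty.\tag{6.2}$$

Along a subsequence, $I_j$ tends to a point $\xi_0$ and $g(I_j)$ tends to a point $g_0$. Moreover, the arcs $v(I_j)$ converge in the Hausdorff distance to a compact connected subset $Z_0$ of

$$Z=\{v\,;\ f(u)-\xi_0u=g_0\}.$$

**3.** The matrix $M(\xi_0,v)$ is the Jacobian of the map $v\mapsto f(u)-\xi_0u$. If it is invertible at a point of $Z_0$, that point is isolated in $Z$, and $Z_0$ reduces to it. Otherwise, by strict hyperbolicity, $0$ is a simple eigenvalue of $M$ at every point of $Z_0$.

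In both cases, for some $a>0$, the nonzero eigenvalues have modulus $\ge3a$ on $Z_0$. Near $\{\xi_0\}\times Z_0$ we thus have smooth orthogonal projections, associated with the eigenvalues $\ge2a$, with those $\le-2a$, and with the small eigenvalue, if there is one. Decompose $p=v'$ accordingly:

$$p=p_++p_-+p_0.$$

Notice that $p$ never vanishes, being a nonzero solution of the linear equation (4.2).

On $I_j$, the derivatives of the projections with respect to $\xi$ are $O(1+|p|)=O(\delta_j/\varepsilon_j)$. Hence, for some $\beta=\beta_j\to0$ with $\beta_j^2\ge\delta_j$,

$$\varepsilon|p_+|'\ge2a|p_+|-\beta^2|p|,\qquad \varepsilon|p_-|'\le-2a|p_-|+\beta^2|p|,\qquad \varepsilon|p_0'|\le\beta^2|p|.\tag{6.3}$$

Consider the cone

$$|p_+|\ge\max\{|p_-|,\ \beta|p_0|\}.$$

In this cone $|p|\le3|p_+|/\beta$. For $j$ large, (6.3) then gives $\varepsilon|p_+|'\ge a|p_+|$, while $\varepsilon|p_-|'$ and $\varepsilon\beta|p_0|'$ are at most $3\beta|p_+|$. The cone is therefore forward invariant, so $p$ lies in it on a final subinterval of $I_j$, possibly empty. On that subinterval,

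$$\int|p|\,d\xi\le\frac3\beta\int|p_+|\,d\xi\le\frac{3}{a\beta}\,\sup_{I_j}\varepsilon|p|\le\frac{6\delta_j}{a\beta}\to0.$$

In the same way, the cone $|p_-|\ge\max\{|p_+|,\beta|p_0|\}$ is backward invariant. It accounts for an initial arc whose length tends to zero.

On the remaining middle interval one has $|p_\pm|<\beta|p_0|$. By (6.2), the corresponding arcs have lengths tending to infinity. In particular, the small eigenvalue is present.

**4.** Parametrize these middle arcs by arclength. Their unit tangents are continuous and lie within $O(\beta_j)$ of the eigenspace of the small eigenvalue. A subsequence therefore converges to a unit speed integral curve $\gamma:[0,\infty[\,\to Z_0$ of the line field $\ker M(\xi_0,\cdot)$.

Let $v_*$ be a limit point of $\gamma$ at infinity. Since $M$ has rank $n-1$ at $v_*$, near this point the set $Z$ is contained in a single smooth arc. Whenever $\gamma$ comes close enough to $v_*$, it runs along this arc with unit speed, and so passes through $v_*$.

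This happens infinitely often, hence twice with the same tangent. By uniqueness for ordinary differential equations, $\gamma$ is periodic. Its image in $\Omega$ is a closed contact curve. $\square$

## 7 - Gas dynamics and magnetohydrodynamics

For each fixed $s$, the first two equations in (1.9) have the form (1.1), with

$$u=(w,z),\qquad f=(-z,-\sigma),\qquad \eta=E,\qquad q=-\sigma\cdot z,\qquad v=(\sigma,z).$$

We shall return the dissipated energy to the medium in the form of heat. When $s$ varies, (3.2) acquires one more term:

$$dH=\big(f-\xi u-g\big)\cdot dv+\big(\eta-v\cdot u\big)\,d\xi-v\cdot dg+\xi\theta\,ds.\tag{7.1}$$

**Proof of Theorem 3. 1.** For small $\delta>0$, replace $e$ by $e_\delta=e+\delta|w|^2/2$. Then (H) holds for each $s$, and $\theta$ is unchanged. A subscript $\delta$ refers to this modified system, and $v=(\sigma_\delta,z)$.

Choose a smooth function $\chi(\xi,s)$ with values in $[0,1-\delta]$ such that

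- $\chi=0$ if $|\xi|\le\delta$ or $s\ge1/\delta$;
- $\chi=1-\delta$ if $|\xi|\ge2\delta$ and $s\le1/\delta-1$.

Set $\varepsilon=\delta^2$. On $[-R,R]$ we solve

$$\varepsilon v''=f_\delta'-\xi u',\qquad -\xi\,\theta\,s'=\chi\,\varepsilon|v'|^2,\qquad (u,s)(\pm R)=(u^\pm,s^\pm).\tag{7.2}$$

Given $v\in C^1$, the second equation determines $s$ on each side of the origin. The function $s$ increases toward $\xi=0$, is constant near $0$ on each side, and takes values in $[s_*,1/\delta]$. Both $s$ and $w$ may jump at $\xi=0$, but $\xi u$ and $f_\delta=(-z,-\sigma_\delta)$ are continuous.

Define $g=(g_1,g_2)$ and $c$ by (4.3), and set $F=(F_1,F_2)=\varepsilon v'$. By (7.1),

$$g'=-u,\qquad c'=\eta_\delta+(1-\chi)\,\varepsilon|v'|^2.\tag{7.3}$$

Let $\bar u$ be as in Section 4. Choose a smooth $\bar s(\xi)\ge s_*$ which equals $s^\pm$ for $\pm\xi\ge1$ and satisfies $\bar s\le s^\pm$ for $\pm\xi>0$. Thus $s\ge\bar s$. Define

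$$\rho=\delta\varepsilon|v'|^2+\eta_\delta(u|\bar u)+e(w,s)-e(w,\bar s),\qquad \mathcal E=\int_{-R}^R\rho\,d\xi,$$

where the relative entropy is computed at $s=\bar s$. Repeating Step 1 of Proposition 4.1 with (7.1) in place of (3.2), we obtain

$$\mathcal E\le C+C\int_{-1}^1|g|\,d\xi,\tag{7.4}$$

with $C$ independent of $\delta$ and $R$.

We record three facts, all uniform in $\delta$. First, $|F|^2\le\delta\rho$. Second, $\rho$ controls $|w|$ and $|z|^2$, in the sense that $|w|+|z|^2\le C(1+\rho)$. Third, by (E1), a bound on $\rho$ confines $(w,z,s)$ to a compact set. For the last two, notice that a strictly convex function with an interior minimum grows at least linearly.

**2.** Keep $\delta$ fixed. Steps 2 and 4 of Proposition 4.1 use only (4.3), the identity $g'=-u$, the estimate (4.5), and the following facts:

- $u$ and $f$ are bounded when $v$ is bounded;
- the first inequality in (4.1) holds;
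- $f$ is bounded when $\eta(u|\bar u)$ is bounded.

All of these hold here, uniformly for $s\in[s_*,1/\delta]$. The factor $\delta$ in front of the dissipation only affects the constants.

Step 3 applies as well, with $s$ determined by $\tilde v$ through (7.2). Indeed, when the viscosity in the first equation is raised to $\varepsilon/\lambda$, the last term in (7.3) becomes $(\varepsilon/\lambda-\chi\varepsilon)|v'|^2\ge\delta(\varepsilon/\lambda)|v'|^2$.

Hence (7.2) has a solution, and $\mathcal E\le C_\delta$ independently of $R$. We take $R=C_\delta+1/\delta$.

**3.** We claim that $\mathcal E\le C$ uniformly in $\delta$. Let $0<\alpha<1$ and set $L=\alpha\mathcal E$. We can assume $L\ge1$. Choose $\xi_1\in[1,1+L]$ with $\rho(\xi_1)\le1/\alpha$.

At $\xi_1$, the quantities $w,\sigma_\delta,F$ are bounded by $C_\alpha$, while $|z|\le C/\sqrt\alpha$. Since $g_2=-\sigma_\delta-\xi z-F_2$ and $g_2'=-z$, the Cauchy–Schwarz inequality gives

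$$\sup_{[-1,1]}|g_2|\le C_\alpha+C\sqrt\alpha\,\mathcal E.$$

Next, from $g_1=-z-\xi w-F_1$ and $g_1'=-w$ we deduce

$$(g_1/\xi)'=(z+F_1)/\xi^2.$$

The function $z+F_1$ is the sum of a bounded function and a function with $L^2$ norm $\le C\sqrt{\mathcal E}$. Moreover, $|g_1(\xi_1)/\xi_1|\le C_\alpha$. Integrating from $\xi_1$, we find

$$|g_1(\xi)|\le C_\alpha+C\sqrt{\mathcal E/\xi}\qquad\text{for }0<\xi\le1.$$

The same bound holds for negative $\xi$, with $|\xi|$ in place of $\xi$. Inserting these estimates in (7.4), with $\alpha$ small, proves the claim.

It follows that $\|F\|_{L^2}\to0$ as $\delta\to0$. Moreover, $w$ is bounded in $L^1_{loc}$, $z$ in $L^2_{loc}$, and $g$ in $BV_{loc}$.

**4.** Near the state $(u^+,s^+)$, the equations (7.2) give $|\xi s'|\le C|F||v'|$. Hence

$$\varepsilon v''=Mv'+O(1)\,|F|\,|v'|.$$

As in Step 5 of Proposition 4.1, choose a point $\xi_1$, in a fixed interval far to the right, at which $\rho$ is small. There $(u,s)$ is close to $(u^+,s^+)$ and $|F|\le\sqrt\delta$. For $\xi\ge\xi_1$ one then has

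$$|F(\xi)|\le\sqrt\delta\,e^{-(\xi-\xi_1)/\varepsilon},$$

and $(u,s)$ varies by $O(\sqrt\delta)$. The same holds on the left.

Hence, for some fixed $\Lambda$, $(u,s)\to(u^\pm,s^\pm)$ uniformly on $\pm\xi\ge\Lambda$. The nondecreasing functions $c$ are therefore locally bounded, uniformly in $\delta$.

**5.** Fix a small $r>0$ and consider the set $J_r=\{r\le|\xi|\le1/r\}$. Each of the intervals $]0,r[$ and $]-r,0[$ contains a point where $\rho\le C/r$. By monotonicity, $s$ is uniformly bounded on $J_r$. For small $\delta$ we thus have $\chi=1-\delta$ on $J_r$, and (7.2) yields

$$\int_{J_r}\frac{|F|\,|v'|}{\theta}\,d\xi\le C_r.\tag{7.5}$$

At points of $J_r$ where $|F|\le1$, both $z+\xi w$ and $\sigma_\delta+\xi z$ are bounded. Hence so is $\sigma-(\xi^2-\delta)w$. By (E2), $w$ and $v$ are bounded at these points.

At all points of $J_r$, convexity gives

$$\delta|w-w^+|\le|\sigma_\delta(w,s)-\sigma_\delta(w^+,s)|.$$

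Therefore $|\sigma|\le C(1+|v|)$, and $\theta\le C(1+|v|)$ by (E2).

Outside a fixed ball, (7.5) now bounds the total variation of $\log(1+|v|)$. We conclude that $v$ and $\theta$ are uniformly bounded on $J_r$. In turn, by (7.5),

$$(1-\chi)\,\varepsilon|v'|^2\to0\qquad\text{in }L^1(J_r).\tag{7.6}$$

Since $\xi w=-z-g_1-F_1$, the functions $w$ are bounded in $L^2(J_r)$. So are the functions $\eta_\delta$, because by convexity

$$0\le e_\delta(w,s)\le e_\delta(w^+,s)+\sigma_\delta\cdot(w-w^+).$$

**6.** Let $\delta\to0$. Along a subsequence, the functions $s,g,c$ converge pointwise for $\xi\ne0$, and the functions $u$ generate probability measures $\nu_\xi$. We denote the limits again by $s,g,c$.

As in Section 5, (3.3) holds, with $f$ and $H$ evaluated at $s(\xi)$. By (7.3), (7.6) and the $L^2$ bounds, $g$ and $c$ are locally absolutely continuous for $\xi\ne0$, with

$$g'=-\int u\,d\nu_\xi,\qquad c'=\int\eta(u,s)\,d\nu_\xi.$$

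The monotone function $s$ is differentiable almost everywhere, and $\xi s'\le0$. Apply Lemma 2.1 with parameters $y=(\xi,g,s)$. By (7.1), for a.e. $\xi$ and every $a\in\operatorname{supp}\nu_\xi$,

$$\int\eta(u|a)\,d\nu_\xi(u)=\xi\,\theta(a,s)\,s'\le0.$$

Hence $\nu_\xi$ is a Dirac mass, at a point which we call $(w(\xi),z(\xi))$. These limit functions satisfy

$$g_1=-z-\xi w,\qquad g_2=-\sigma-\xi z,\qquad c=\xi E+\sigma\cdot z.\tag{7.7}$$

**7.** The function $g_2$ is continuous at the origin, because the approximate velocities are bounded in $L^2_{loc}$. Set

$$m=g_1(0-)-g_1(0+),\qquad \mu=c(0+)-c(0-)\ge0.$$

On the whole line we then have

$$g_1'=-w-m\delta_0,\qquad g_2'=-z,\qquad c'=E+\mu\delta_0.$$

Together with (7.7), these identities give the local integrability and the three conservation laws stated in the theorem. The entropy condition is the monotonicity of $s$.

Since $E+|w|$ is locally integrable, there are sequences $\xi\to0\pm$ along which (7.7) holds and $|\xi|(E+|w|)\to0$. Along these sequences,

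$$z\to-g_1(0\pm),\qquad \sigma\to\sigma_0:=-g_2(0),\qquad c\to-\sigma_0\cdot g_1(0\pm).$$

Hence $\mu=\sigma_0\cdot m$.

Finally, for every $a\in\mathcal O$ the approximate solutions satisfy

$$c'\ge e(w,s_*)\ge e(a,s_*)+\sigma(a,s_*)\cdot(w-a).$$

Integrate over $[-r,r]$, let $\delta\to0$, and then let $r\to0$. This gives $\mu\ge\sigma(a,s_*)\cdot m$, proving (1.10). $\square$

**Remark 7.1.** In ideal magnetohydrodynamics, let $\tau$ be the specific volume, $b\ne0$ the constant longitudinal field, and $B\in\mathbb R^2$ the transverse field. The equations take the form (1.9) with

$$w=(\tau,\ \tau B/b),\qquad e=\tau^{1-\gamma}\exp(s)+\tfrac12\tau|B|^2,\qquad \sigma=\big(-p-\tfrac12|B|^2,\ bB\big),$$

where $p=(\gamma-1)\tau^{-\gamma}\exp(s)$ and $\gamma>1$.

Condition (E1) holds because $|w_\perp|^2/\tau$ is convex, and its Hessian degenerates only in the direction of $w$. For (E2), notice that $\theta=p\tau/(\gamma-1)\le C(1+p)$. Moreover, the first component of $\lambda w-\sigma$ is $\lambda\tau+p+|B|^2/2$, and a bound on it controls $w$.

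Write $m=(m_1,m_\perp)$ and $\sigma_0=(-p_0-|B_0|^2/2,\ bB_0)$, with $p_0\ge0$. If $m=0$, then $\mu=0$. Otherwise the supremum in (1.10) is finite only if $m_1>0$, and it then equals $b^2|m_\perp|^2/(2m_1)$. Completing the square, (1.10) becomes

$$p_0=0,\qquad b\,m_\perp=m_1B_0,\qquad \mu=\tfrac12m_1|B_0|^2.$$

This describes a gap of width $m_1t$, with zero gas pressure, which contains only the magnetic field $B_0$ and its energy. It is the usual representation of a vacuum in Lagrangian coordinates [W].

For the Euler equations one has $d=1$, $w=\tau>0$ and $\sigma=-p<0$. In this case (1.10) gives $m\ge0$, $p_0m=0$ and $\mu=0$.
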